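\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\bG}{\mathbf G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\et}{\text{\rm\'et}}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\trdeg}{tr.deg}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Coker}{Coker}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{conjecture}{Conjecture}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\begin{document}

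\title[Serre's conjecture II in motivic cohomology]{Serre's conjecture II and the period-index theorem in the motivic cohomology of function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Principal bundles; Central simple algebras; Motivic cohomology}

\begin{abstract}
Let $K$ be the function field of a $d$-dimensional variety over an algebraically closed field of characteristic zero. Let $W$ be a smooth compactification of a principal bundle under a semi-simple simply-connected $K$-group. We prove that the norm map
\[
  A_0(W,K^M_n)\to K^M_n(K)
\]
is bijective for $n\ge d-2$, and that the corresponding statement holds in every degree of motivic cohomology. The bound is sharp. In the same weights, the motivic cohomology of a central simple algebra does not change when its index is replaced by its period.

Both results come from one vanishing theorem: a birational sheaf that vanishes on function fields of $s$-dimensional varieties has no cohomology over $K$ in weights $\ge d-s$. As an application, the Quillen--Lichtenbaum property holds, up to a factor equal to the period, for division algebras over function fields of threefolds.
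\end{abstract}

\maketitle

\section{Introduction}

A principal bundle under a reductive group scheme over a regular semi-local domain containing a field is determined by its generic fibre. This is the Grothendieck--Serre conjecture, proved in~\cite{FP} and~\cite{Pan}; see~\cite{Liu} for unramified regular local rings of mixed characteristic. It reduces the local study of bundles on a smooth variety to the study of bundles over its function field~$K$.

Suppose that the ground field is algebraically closed and that the variety has dimension $d$. For $d\le2$ there are two basic theorems. Bundles under semi-simple simply-connected groups over $K$ are trivial (Serre's conjecture II, completed for these fields in~\cite{dJHS}), and the index of a central simple $K$-algebra equals its period~\cite{dJ}. Both statements are false for $d\ge3$. Following Kato and Kuzumaki~\cite{KK}, one expects to recover them by passing to Milnor $K$-theory in degree $d-2$. Izquierdo and Lucchini Arteche~\cite{ILA} made this precise for bundles.

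\begin{conjecture}
Let $F$ be a field of cohomological dimension at most $n+2$, and let $\cG$ be a principal bundle under a semi-simple simply-connected $F$-group. Then $K_n^M(F)$ is generated by the norms from the finite extensions of $F$ that trivialize~$\cG$.
\end{conjecture}

This is a statement about generators of one motivic cohomology group of weight $n$. The main result of this paper determines, for function fields, the relations among these generators, and does the same for all the other motivic cohomology groups of weight $n$. The proof is not specific to bundles. It turns any theorem about zero-cycles over function fields of dimension $s$ into a theorem about weights $\ge d-s$ over function fields of dimension $d$.

For division algebras we fall short of the strongest statement one can hope for. Suslin conjectured that $SK_1$ vanishes in cohomological dimension three~\cite{Sus91}. One may ask, more generally, for the Quillen--Lichtenbaum property of such algebras. We prove that property for threefolds only up to a factor equal to the period, and Suslin's conjecture is not proved here.

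\subsection{History of the topic}
The closest earlier results are the following.

\smallskip $\bullet$ Over function fields of surfaces, $R$-equivalence on simply-connected groups was computed by Colliot-Th\'el\`ene, Gille and Parimala~\cite{CGP}. Rational points on projective homogeneous varieties were treated in~\cite{BCS}, \cite{dJHS} and~\cite{Zhu}.

\smallskip $\bullet$ Izquierdo~\cite{Izq} proved the Kato--Kuzumaki conjectures for function fields of complex varieties. The conjecture above is deduced in~\cite{ILA} from Serre's conjecture II, by a transfer principle for norm groups, and is proved there for groups without factors of type $E_6$ or $E_7$. These results concern the surjectivity of norms. What is new in Theorem~\ref{th:bundles} is the injectivity and the statement in the other degrees.

\smallskip $\bullet$ Kahn and Levine~\cite{KL} introduced higher Chow groups with coefficients in a birational sheaf, and related them to the $K$-theory of central simple algebras. They computed the first groups when the index is square-free. Suslin's conjecture was proved by Rost for biquaternion algebras (see~\cite{Mer}). For arithmetic fields see~\cite{Bha} and~\cite{Mat}.

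\smallskip $\bullet$ Suslin~\cite{Sus00} showed that higher Chow groups of weight $\ge d$ with finite coefficients agree with \'etale cohomology. He moved cycles until they were quasi-finite over the simplex, and then applied the comparison theorem of Suslin and Voevodsky~\cite{SV}. Our proof follows his plan. We allow fibres of dimension up to $s$, and observe that the coefficients then disappear locally for the $h$-topology.

\section{Main results}\label{sect:main}

Throughout, $k$ is an algebraically closed field of characteristic zero, and $K$ is a finitely generated extension of $k$ of transcendence degree $d$. Weights $n$ are non-negative integers.

A \emph{birational sheaf} over $K$ is a presheaf with transfers $\cF$ on smooth $K$-schemes that takes dense open immersions to isomorphisms. It has a value $\cF(L)$ on every extension $L$ of $K$. We write $H^i(K,\cF(n))$ for the motivic cohomology of $K$ with coefficients in $\cF\otimes\Z(n)$. The facts we need about these groups are collected in the Appendix.

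For a smooth projective $K$-variety $W$ there is a birational sheaf $h_0(W)$ with $h_0(W)(L)=\CH_0(W_L)$, and a morphism $\deg:h_0(W)\to\Z$. Put
\[
 A_0(W,K_n^M)=\Coker\Bigl(\bigoplus_{\dim x=1}K^M_{n+1}(K(x))\xrightarrow{\ \partial\ }\bigoplus_{\dim x=0}K^M_n(K(x))\Bigr),
\]
where $x$ runs over the points of $W$.

\begin{theorem}\label{th:bundles}
Let $W$ be one of the following $K$-varieties:\\
\indent{\rm(a)} a smooth projective compactification of a principal bundle $\cG$ under a semi-simple simply-connected $K$-group $\bG$;\\
\indent{\rm(b)} a projective homogeneous variety, under a connected linear $K$-group, that has a universal torsor (equivalently, whose elementary obstruction vanishes).\\
Then for all $n\ge d-2$ and all $i$ the degree induces an isomorphism
\[
 H^i(K,h_0(W)(n))\xrightarrow{\ \sim\ }H^i(K,\Z(n)).
\]
In particular, the norm map $A_0(W,K_n^M)\to K_n^M(K)$ is bijective for $n\ge d-2$.
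\end{theorem}

There is no restriction on the type of $\bG$. In case (a) the bundle $\cG$ is trivial over the residue field $L$ of any point of $W$. Indeed, it has an $L((t))$-point, and the Grothendieck--Serre conjecture holds over $L[[t]]$. So Theorem~\ref{th:bundles} contains the conjecture of the Introduction for the field $K$.

\begin{remark*}
The bound $n\ge d-2$ is sharp. Let $K=k(x_1,\dots,x_d)$ with $d\ge3$. Take the $G_2$-bundle, or the Pfister quadric, attached to the symbol $\{x_1,x_2,x_3\}$. By the projection formula, the product of this symbol with a norm from $W$ is divisible by $2$. Since $\{x_1,\dots,x_d\}$ is not divisible by $2$, the element $\{x_4,\dots,x_d\}\in K^M_{d-3}(K)$ is not in the image of the norm map.
\end{remark*}

Let $A$ be a central simple $K$-algebra. There are birational subsheaves $\Z_A\subset\Z_A^{\per}\subset\Z$ with
\[
 \Z_A(L)=\ind(A_L)\,\Z,\qquad \Z_A^{\per}(L)=\per(A_L)\,\Z .
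\]
The groups $H^i(K,\Z_A(n))$ are the motivic cohomology groups of $A$. They form the second page of a spectral sequence converging to $K_*(A)$.

\begin{theorem}\label{th:algebras}
Let $A$ be a central simple $K$-algebra of period $e$ and arbitrary index. For all $n\ge d-2$ and all $i$ the map
\[
 H^i(K,\Z_A(n))\to H^i(K,\Z_A^{\per}(n))
\]
is an isomorphism. The kernel and the cokernel of $H^i(K,\Z_A(n))\to H^i(K,\Z(n))$ are killed by $e$ if $n\ge d-2$, and are zero if $n\ge d-1$.
\end{theorem}

Theorems~\ref{th:bundles} and~\ref{th:algebras} are deduced from a general vanishing theorem. Let $s\ge0$. An extension $L$ of $K$ is called an \emph{$s$-field} if it is finitely generated, of transcendence degree at most $s$, over an algebraically closed subfield that contains~$k$.

\begin{theorem}\label{th:vanishing}
Let $\cF$ be a birational sheaf over $K$ such that $\cF(L)=0$ for every $s$-field $L$. Then
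\[
 H^i(K,\cF(n))=0\qquad\text{for all $i$ and all $n\ge d-s$.}
\]
\end{theorem}

\begin{corollary*}
Let $f:\cF\to\cF'$ be a morphism of birational sheaves over $K$ that is bijective on all $s$-fields. Then $H^i(K,\cF(n))\to H^i(K,\cF'(n))$ is bijective for all $i$ and all $n\ge d-s$.
\end{corollary*}
\begin{proof}
By (B1) of the Appendix, the kernel and the cokernel of $f$ are birational sheaves that vanish on $s$-fields. Apply Theorem~\ref{th:vanishing} to them and use the long exact sequences.
\end{proof}

The corollary applies equally to the image of $\deg:h_0(W)\to\Z$ for other smooth projective $W$. One can take $s=1$ if $W$ is rationally connected~\cite{GHS}. By the Tsen--Lang theorem, one can take any $s$ with $m^s\le r$ if $W$ is a hypersurface of degree $m$ in $\P^r$.

\subsection{Organization of the paper}
Sections~\ref{sect:red1} and~\ref{sect:red2} reduce Theorems~\ref{th:bundles} and~\ref{th:algebras} to Theorem~\ref{th:vanishing}. That theorem is proved in Section~\ref{sect:proof}, which begins with an outline. Section~\ref{sect:application} contains the application to the $K$-theory of division algebras. The Appendix lists the known properties (B1)--(B6) of birational sheaves.

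\section{Reducing Theorem~\ref{th:bundles} to Theorem~\ref{th:vanishing}}\label{sect:red1}

\begin{proposition}\label{pr:surfaces}
Let $W$ be as in Theorem~\ref{th:bundles}. For every $2$-field $L$ the map $\deg:\CH_0(W_L)\to\Z$ is bijective.
\end{proposition}
\begin{proof}
A purely transcendental extension does not change $\CH_0$. So we may assume that $L$ is the function field of a surface over an algebraically closed field. Then every finite extension $L'$ of $L$ is such a field too.

Consider case (a). By Serre's conjecture II for these fields~\cite{dJHS}, the bundle $\cG_L$ is trivial, so $W_L$ is a compactification of $\bG_L$. We have $\bG(L')/R=1$ for every finite $L'/L$. For the factors of type other than $E_8$ this is proved in~\cite[\S4]{CGP}. The factors of type $E_8$ are Weil restrictions of groups that are split by~\cite{dJHS}, so they are rational. It follows that a closed point $x$ of $\bG_L$ is rationally equivalent on $W_L$ to $\deg(x)$ times the unit element. Every zero-cycle on $W_L$ can be moved into $\bG_L$, and the assertion follows.

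Consider case (b). The variety $W_L$ has a universal torsor, obtained by base change. Over the function field of a surface, a projective homogeneous variety with a universal torsor has a rational point~\cite{Zhu}. Hence $W_L$ is a quotient of a reductive $L$-group by a parabolic $L$-subgroup. It is therefore $L$-rational, and $\CH_0(W_L)=\Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:bundles}]
By Proposition~\ref{pr:surfaces}, the Corollary applies to the morphism $\deg:h_0(W)\to\Z$ with $s=2$. This gives the first assertion. By (B5), the second assertion is the case $i=n$ of the first.
\end{proof}

\section{Reducing Theorem~\ref{th:algebras} to Theorem~\ref{th:vanishing}}\label{sect:red2}

We first construct the two sheaves. Let $Y$ be the Severi--Brauer variety of $A$. Then $\Z_A$ is the image of $\deg:h_0(Y)\to\Z$. Put
\[
 \Z_A^{\per}=\sum_{j=1}^{e}j\cdot\Z_{A^{\otimes j}}\subset\Z .
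\]
Both are birational sheaves by (B1). For any $L$, the number $\per(A_L)$ divides each $j\cdot\ind(A_L^{\otimes j})$, with equality for $j=\per(A_L)$. So $\Z_A^{\per}$ has the required values.

\begin{proof}[Proof of Theorem~\ref{th:algebras}]
Index and period agree over a $2$-field~\cite{dJ}. Thus the Corollary applies to $\Z_A\subset\Z_A^{\per}$ with $s=2$, which proves the first assertion. The sheaf $\Z/\Z_A^{\per}$ is killed by $e$, hence so are the groups $H^i(K,(\Z/\Z_A^{\per})(n))$. This proves the assertion about the kernel and the cokernel for $n\ge d-2$. Finally, $A$ splits over every $1$-field by Tsen's theorem. So the Corollary applies to $\Z_A\subset\Z$ with $s=1$.
\end{proof}

\section{Proof of Theorem~\ref{th:vanishing}}\label{sect:proof}

We begin with three reductions.

First, an element of $\cF(L)$ vanishes over the algebraic closure of $L$, which is an $s$-field. So it vanishes over a finite extension, and it is torsion by the transfer argument. Thus $\cF$ is the filtered union of its birational subsheaves of $N$-torsion elements. By (B2) and (B3) we may assume that $\cF$ is killed by an integer $N\ge1$. Put $\Lambda=\Z/N$.

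Second, if $n=0$, then $d\le s$ and $K$ is itself an $s$-field. In this case there is nothing to prove.

Third, if $n>d$, we replace $K$ by $K(x_1,\dots,x_{n-d})$. The hypothesis on $\cF$ is preserved, and by (B4) the cohomology over $K$ injects into the cohomology over the new field.

From now on $1\le n\le d$, and we put
\[
 t=d-n,\qquad\text{so that}\quad 0\le t\le s .
\]

\subsection{An outline of the proof}
By (B3), the groups $H^i(K,\cF(n))$ are the homology groups of a complex $z^n(K,\bullet;\cF)$. Its terms consist of cycles of codimension $n$ on the simplices $\Delta^m_K$, with coefficients in $\cF$. The simplex is defined over $k$, so such a cycle maps to $\Delta^m_k$, and the expected dimension of the fibres is $t$.

We define a presheaf with transfers $\Psi$ on smooth \emph{$k$-schemes}. The group $\Psi(T)$ consists of the cycles on $T_K$ all of whose fibres over $T$ have dimension at most $t$. We then show that

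\smallskip
\indent (i) every homology class of $z^n(K,\bullet;\cF)$ comes from $\Psi(\Delta^\bullet_k)$;\\
\indent (ii) every section of $\Psi$ vanishes on an alteration of the base;\\
\indent (iii) property (ii) forces the complex $\Psi(\Delta^\bullet_k)$ to be acyclic.
\smallskip

The hypothesis on $s$-fields enters in (ii). The assumption that $k$ is algebraically closed enters in (iii).

\subsection{The presheaf $\Psi$}
Let $T$ be a $k$-scheme of finite type, and let $T_K=T\times_k\spec K$. For a point $v\in T_K$ with image $x\in T$, put
\[
 \delta(v)=\trdeg\bigl(\kappa(v)/\kappa(x)\bigr).
\]
Note that $\kappa(v)$ is generated by $\kappa(x)$ and $K$.

\begin{definition}
A closed subset $V\subset T_K$ is \emph{thin} if $\delta(v)\le t$ for all $v\in V$. It is \emph{thin over} an open subset $T^\circ\subset T$ if $V\cap T^\circ_K$ is thin.
\end{definition}

\begin{lemma}\label{lm:codim}
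Let $T$ be smooth and connected, and let $V\subset T_K$ be thin. Every point $v\in V$ has codimension at least $n$ in $T_K$. If the codimension is $n$, then $v$ lies over the generic point of $T$.
\end{lemma}
\begin{proof}
Let $x\in T$ be the image of $v$. Computing the transcendence degree of $\kappa(v)$ over $k$ in two ways, we get
\[
 d+\dim T-\codim v=\dim\overline{\{x\}}+\delta(v)\le\dim T+t .
\]
Both assertions follow.
\end{proof}

\begin{lemma}\label{lm:corr}
Let $T$ and $T'$ be smooth $k$-schemes, and let $\Gamma\subset T'\times T$ be a closed subscheme finite over $T'$. If $V\subset T_K$ is thin, then the image $V'$ of $\Gamma_K\times_{T_K}V$ in $T'_K$ is closed and thin.
\end{lemma}
\begin{proof}
It is closed because $\Gamma\to T'$ is finite. Let $\gamma\in\Gamma_K$ lie over $v\in V$. The field $\kappa(\gamma)$ is generated by $\kappa(v)$ and the residue field of the image of $\gamma$ in $\Gamma$. Hence $\delta(\gamma)\le\delta(v)\le t$. Since $\Gamma\to T'$ is finite, the image $v'$ of $\gamma$ in $T'_K$ has $\delta(v')=\delta(\gamma)$.
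\end{proof}

For a smooth $k$-scheme $T$ put
\[
 \Psi(T)=\varinjlim_{V\text{ thin}}H^{2n}_V(T_K,\cF(n)).
\]
Consider a finite correspondence from $T'$ to $T$ with support $\Gamma$. In the notation of Lemma~\ref{lm:corr}, it restricts to a correspondence from $T'_K-V'$ to $T_K-V$. So it defines a morphism
\[
 \Z_{tr}(T'_K)/\Z_{tr}(T'_K-V')\to\Z_{tr}(T_K)/\Z_{tr}(T_K-V),
\]
and hence a map of cohomology groups with supports. In this way $\Psi$ becomes a presheaf of $\Lambda$-modules with transfers on smooth $k$-schemes.

The intersection of a thin subset of $\Delta^m_K$ with a face is thin. By Lemma~\ref{lm:codim}, a thin subset is therefore admissible in the sense of (B3). We obtain a morphism of complexes
\begin{equation}\label{eq:incl}
 \Psi(\Delta_k^\bullet)\to z^n(K,\bullet;\cF).
\end{equation}

\subsection{Proof of property (i) from the outline}
We use Suslin's generic equidimensionality theorem \cite[Theorem~1.1]{Sus00}; see also \cite[Lecture~18]{MVW}. It says the following. Let $S$ be an affine $k$-scheme of finite type, let $t\ge0$, and let $\overline V\subset\A^r\times S$ be closed of dimension at most $r+t$. Let $Z\subset\A^r$ be an effective divisor. Then any $S$-morphism $Z\times S\to\A^r\times S$ extends to an $S$-morphism $\Phi:\A^r\times S\to\A^r\times S$ such that the fibres of $\Phi^{-1}(\overline V)\to\A^r$ over $\A^r-Z$ have dimension at most $t$.

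Denote by $\partial\Delta^r$ the union of the proper faces of $\Delta^r$. We call its complement the \emph{interior} of $\Delta^r$.

\begin{lemma}\label{lm:extend}
Let $V\subset\Delta^j_K$ be closed of codimension at least $n$. Let $r\ge1$ and $r\ge j$. Every $K$-morphism $\partial\Delta^r_K\to\Delta^j_K$ extends to a $K$-morphism $h:\Delta^r_K\to\Delta^j_K$ such that $h^{-1}(V)$ is thin over the interior of $\Delta^r_k$.
\end{lemma}
\begin{proof}
Replace the target by $\Delta^j_K\times\A^{r-j}\cong\A^r_K$ and $V$ by $V\times\A^{r-j}$, and let the new coordinates of the given morphism be zero. Choose an affine $k$-variety $S$ with function field $K$ over which this morphism is defined. The closure of $V$ in $\A^r\times S$ has dimension at most $r+d-n=r+t$. Apply Suslin's theorem with $Z=\partial\Delta^r$, pass to the generic point of $S$, and project back to $\Delta^j_K$.
\end{proof}

\begin{proposition}\label{pr:moving}
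The morphism \eqref{eq:incl} is surjective on homology.
\end{proposition}
\begin{proof}
Let $x\in z^n(K,m;\cF)$ be a cycle. Since $n\ge1$, the complex vanishes in degree $0$, so we may assume $m\ge1$. Choose an admissible $V_m\subset\Delta^m_K$ that supports $x$. For $j<m$ define $V_j\subset\Delta^j_K$ as the union of the preimages of $V_m$ under all face embeddings $\Delta^j\to\Delta^m$. These sets are admissible, and $\iota^{-1}(V_j)\subset V_{j'}$ for every face embedding $\iota:\Delta^{j'}\to\Delta^j$. By (B2), the boundary of $x$ vanishes already in $H^{2n}_{V_{m-1}}(\Delta^{m-1}_K,\cF(n))$.

Write $[j]=\{0,\dots,j\}$. By a \emph{chain} we mean a strictly increasing sequence
\[
 \sigma=\bigl((a_0,\varepsilon_0)<\dots<(a_r,\varepsilon_r)\bigr)
\]
in the partially ordered set $[j]\times[1]$, where $j\le m$. Let $d_l\sigma$ be the chain obtained by omitting the $l$-th term. We construct $K$-morphisms $h_\sigma:\Delta^r_K\to\Delta^j_K$ with the following properties:

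\smallskip
\indent (1) the restriction of $h_\sigma$ to the $l$-th face is $h_{d_l\sigma}$;\\
\indent (2) $h_{\iota\sigma}=\iota\circ h_\sigma$ for every increasing injection $\iota:[j]\to[j']$ with $j'\le m$;\\
\indent (3) if all $\varepsilon_l$ are zero, $h_\sigma$ is the embedding of the face with vertices $a_0,\dots,a_r$;\\
\indent (4) otherwise, $h_\sigma^{-1}(V_j)$ is thin over the interior of $\Delta^r_k$.
\smallskip

Call $\sigma$ \emph{full} if $\{a_0,\dots,a_r\}=[j]$; then $r\ge j$. Every chain is uniquely of the form $\iota\sigma$ with $\sigma$ full. Because $\iota^{-1}(V_{j'})\subset V_j$, it suffices to treat full chains and to define the remaining morphisms by (2).

We argue by induction on $r$. A full chain with $r=0$ has $j=0$, and we take the identity; (4) holds because $V_0$ is empty. For a full chain with all $\varepsilon_l=0$ we also take the identity. Let $\sigma$ be any other full chain. By (1), the morphisms $h_{d_l\sigma}$ agree on the pairwise intersections of the faces. Since $\partial\Delta^r$ is a divisor with strict normal crossings, they glue to a morphism $\partial\Delta^r_K\to\Delta^j_K$. Lemma~\ref{lm:extend} gives the required $h_\sigma$.

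The simplex $\Delta^r$ is the disjoint union of the interiors of its faces. By (1), (3), (4) and Lemma~\ref{lm:codim}, the set $h_\sigma^{-1}(V_j)$ has codimension at least $n$ in each of these interiors. Hence it is admissible, and we have pull-back maps
\[
 h_\sigma^*:H^{2n}_{V_j}(\Delta^j_K,\cF(n))\to z^n(K,r;\cF).
\]
Let $\tau=((0,1)<\dots<(m,1))$. Property (4) applies to all the subchains of $\tau$, so $h_\tau^{-1}(V_m)$ is thin. Thus $h_\tau^*x$ comes from $\Psi(\Delta^m_k)$. Note that \eqref{eq:incl} is injective by (B2).

Finally, put
\[
 P_j=\sum_{l=0}^j(-1)^l\,h^*_{\sigma_{j,l}},\qquad
 \sigma_{j,l}=\bigl((0,0)<\dots<(l,0)<(l,1)<\dots<(j,1)\bigr).
\]
By (1), (2) and (3), the usual formula for the boundary of a triangulated prism gives
\[
 \partial P_m(x)+P_{m-1}(\partial x)=h_\tau^*x-x .
\]
Since $\partial x=0$, the element $h_\tau^*x$ is a cycle homologous to $x$.
\end{proof}

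\subsection{Proof of property (ii) from the outline}

\begin{proposition}\label{pr:alteration}
Let $T$ be a smooth $k$-scheme and let $q\in\Psi(T)$. There is a proper surjective morphism $f:T'\to T$, with $T'$ smooth, such that $f^*q=0$.
\end{proposition}
\begin{proof}
We may assume that $T$ is connected. Let $V$ be a thin subset that supports $q$. By (B2), $q$ is a finite collection of elements $q_v\in\cF(\kappa(v))$, indexed by the points $v\in V$ of codimension $n$. By Lemma~\ref{lm:codim} these points lie over the generic point of $T$.

Let $\Omega$ be an algebraic closure of $k(T)$. The ring $\kappa(v)\otimes_{k(T)}\Omega$ is a finite product of fields. Each of them contains $K$ and is finitely generated over $\Omega$, of transcendence degree $\delta(v)\le t\le s$. So each is an $s$-field, and $q_v$ vanishes over it. Hence there is a finite extension $E$ of $k(T)$ such that every $q_v$ vanishes over all the factors of $\kappa(v)\otimes_{k(T)}E$.

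Let $T'$ be a resolution of singularities of the normalization of $T$ in $E$. The class $f^*q$ is supported on the preimage $V'$ of $V$, which is thin by Lemma~\ref{lm:corr}. By Lemma~\ref{lm:codim}, the points of $V'$ of codimension $n$ lie over the generic point of $T'$, where $f$ is \'etale. So they are points of the schemes $\spec(\kappa(v)\otimes_{k(T)}E)$, and the components of $f^*q$ at them are the restrictions of the $q_v$. These components are zero, and $f^*q=0$ by (B2).
\end{proof}

\subsection{End of the proof: property (iii) from the outline}
The next proposition is a form of the comparison theorem of Suslin and Voevodsky~\cite[\S7]{SV}. We repeat their argument, because $\Psi$ is defined only on smooth schemes. We use two results.

\smallskip
\indent (R) \emph{Rigidity} \cite{SV}, \cite[Theorem~7.20]{MVW}. Let $H$ be a homotopy invariant presheaf of $\Lambda$-modules with transfers on smooth $k$-schemes. Then the map to $H$ from the constant presheaf $H(\spec k)$ induces an isomorphism of the associated \'etale sheaves.

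\indent (C) \emph{Comparison} \cite[\S10]{SV}. For a $k$-scheme $T$ of finite type one has $H^*_h(T,\Lambda)=H^*_{\et}(T,\Lambda)$.

\begin{proposition}\label{pr:acyclic}
Let $\Psi$ be any presheaf of $\Lambda$-modules with transfers on smooth $k$-schemes that satisfies the conclusion of Proposition~\ref{pr:alteration}. Then the complex $\Psi(\Delta^\bullet_k)$ is acyclic.
\end{proposition}
\begin{proof}
Give the category of smooth $k$-schemes the topology induced by the $h$-topology. \'Etale coverings and proper surjective morphisms are coverings. Every $k$-scheme of finite type has an $h$-covering by smooth schemes. So, by \cite[Exp.~III, Th\'eor\`eme~4.1]{SGA4}, this site has the same sheaves as the $h$-site of all $k$-schemes of finite type. By hypothesis, the sheaf associated with $\Psi$ is zero.

Let $I^\bullet$ be an injective resolution of the constant sheaf $\Lambda$ in the category of sheaves of $\Lambda$-modules. Each $I^j$ is also injective as a presheaf, because sheafification is exact. Below, $\Hom$ is taken in presheaves of $\Lambda$-modules. Note that $\Hom(\Psi,I^\bullet)=0$.

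\smallskip
\emph{Step 1.} For a presheaf $F$, let $F[\A^1]$ be the presheaf $T\mapsto\bigoplus_{a\in\cO(T)}F(T)$. The functor $F\mapsto F[\A^1]$ is exact, and its right adjoint is $G\mapsto G(-\times\A^1)$. Hence the presheaves $I^j(-\times\A^1)$ are injective. By (C) and the homotopy invariance of \'etale cohomology, $I^\bullet\to I^\bullet(-\times\A^1)$ is a quasi-isomorphism of presheaves. Both complexes are bounded below and consist of injectives, so it is a homotopy equivalence.

Consequently the summation map $F[\A^1]\to F$ induces a quasi-isomorphism on $\Hom(-,I^\bullet)$. Its two sections, given by $a=0$ and $a=1$, therefore induce the same map on the cohomology of $\Hom(-,I^\bullet)$.

\smallskip
\emph{Step 2.} Put $C_m(T)=\Psi(T\times\Delta^m)$, and identify $\Delta^m$ with $\A^m$. Define a morphism $C_m[\A^1]\to C_m$ by letting the summand with index $a$ act as the pull-back along $(u,y)\mapsto(u,a(u)y)$. For $a=1$ this is the identity of $C_m$. For $a=0$ it factors through $\Psi$. By Step~1, the complex $\Hom(C_m,I^\bullet)$ is acyclic for each $m$. Hence the total complex of the first quadrant double complex $\Hom(C_\bullet,I^\bullet)$ is acyclic.

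\smallskip
\emph{Step 3.} The homology presheaves of $C_\bullet$ are homotopy invariant presheaves with transfers \cite[Lecture~2]{MVW}. Regard $\Psi(\Delta^\bullet_k)=C_\bullet(\spec k)$ as a complex of constant presheaves. By (R), its map to $C_\bullet$ becomes a quasi-isomorphism after sheafification. By Step~2, the total complex of
\[
 \Hom_\Lambda\bigl(\Psi(\Delta^\bullet_k),I^\bullet(\spec k)\bigr)
\]
is then acyclic.

The complex $I^\bullet(\spec k)$ consists of injective $\Lambda$-modules. By (C) it is a resolution of $\Lambda$, since $k$ is algebraically closed. The $\Lambda$-module $\Lambda$ is itself injective. We conclude that $\Hom_\Lambda(H_m(\Psi(\Delta_k^\bullet)),\Lambda)=0$ for all $m$. A non-zero $\Z/N$-module has a non-zero homomorphism to $\Z/N$, so all these homology groups vanish.
\end{proof}

By Propositions~\ref{pr:alteration} and~\ref{pr:acyclic}, the source of \eqref{eq:incl} is acyclic. By Proposition~\ref{pr:moving}, so is its target. In view of (B3), \emph{Theorem~\ref{th:vanishing} is proved.}

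\section{An application}\label{sect:application}

Let $A$ be a central simple $K$-algebra and let $m\ge1$. Denote by $K_i^{\et}(A;\Z/m)$ the homotopy groups of the \'etale hypercohomology of $\spec K$ with coefficients in the presheaf of spectra $L\mapsto K(A_L)/m$. For $A=K$ and $d\le3$, the Quillen--Lichtenbaum property says that the map below is injective for $i\ge1$ and bijective for $i\ge2$. For general $A$, the transfer argument gives this only up to a power of the index. The known bounds on the index over threefolds are much larger than the period~\cite{Matz}.

\begin{theorem}\label{th:QL}
Let $d\le3$, and let $A$ be a central simple $K$-algebra of period $e$. For every $m\ge1$, the kernel of
\[
 K_i(A;\Z/m)\to K_i^{\et}(A;\Z/m)
\]
is killed by $e$ for $i\ge1$, and its cokernel is killed by $e$ for $i\ge2$.
\end{theorem}
\begin{proof}
For a presheaf of spectra $E$ on the small \'etale site of $K$, let $D(E)$ be the homotopy fibre of $E(K)/m\to\mathbb H_{\et}(K,E/m)$. We use the tower $f_q$, with layers $s_q$, from (B6). It suffices to show that $e$ kills $\pi_iD(f_0)$ for $i\ge1$.

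The complex $(\Z/\Z_A)(q)$ has no cohomology over a field that splits $A$. So its \'etale hypercohomology vanishes, and there is a fibre sequence
\[
 \bigl(R\Gamma(K,(\Z/\Z_A)(q))\otimes^L\Z/m\bigr)[2q-1]\to D(s_q)\to D(\Z(q)[2q]).
\]

Consider the last term. By the Beilinson--Lichtenbaum theorem~\cite{Voe}, one has $R\Gamma(K,\Z/m(q))=\tau_{\le q}R\Gamma_{\et}(K,\mu_m^{\otimes q})$. So the homotopy groups of the last term are the groups $H^j_{\et}(K,\mu_m^{\otimes q})$ with $q<j\le3$, placed in degree $2q-j-1$. All these degrees are $\le0$.

Consider the first term. For $q\ge2$ it is zero by Theorem~\ref{th:algebras}. For $q=0$ it is concentrated in degrees $0$ and $-1$. For $q=1$, Theorem~\ref{th:algebras} allows us to replace $\Z/\Z_A$ by $\Z/\Z_A^{\per}$, so multiplication by $e$ is zero on this term.

Let $i\ge1$. We have shown that $\pi_iD(s_q)=0$ for $q\ne1$, and that $e$ kills $\pi_iD(s_1)$. The field $K$ has finite cohomological dimension, so by (B6) the connectivity of $D(f_q)$ tends to infinity with $q$. It follows that $\pi_iD(f_2)=0$. Hence $\pi_iD(f_1)$ embeds in $\pi_iD(s_1)$. It also maps onto $\pi_iD(f_0)$, because $\pi_iD(s_0)=0$. Thus $e$ kills $\pi_iD(f_0)$.
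\end{proof}

\begin{remark*}
The proof shows that the factor $e$ comes only from the groups $H^i(K,(\Z/\Z_A^{\per})(1))$. The sheaf $\Z/\Z_A^{\per}$ is the subsheaf of the Brauer group generated by the class of $A$, and no longer involves the index. We do not know how to compute these groups in general.
\end{remark*}

\appendix
\section{Birational sheaves}

Here $K$ is any field of characteristic zero, and $\cF$ is a birational sheaf over $K$. For an extension $L$ of $K$, the group $\cF(L)$ is the colimit of $\cF(\spec R)$ over the smooth $K$-subalgebras $R\subset L$. We work in Voevodsky's category $DM^{\rm eff}(K)$, see~\cite{MVW}. For a closed subset $V$ of a smooth $K$-scheme $X$ we put
\[
 H^i_V(X,\cF(n))=\Hom\bigl(\Z_{tr}(X)/\Z_{tr}(X-V),\ \cF\otimes\Z(n)[i]\bigr).
\]

\smallskip
(B1) \cite{KS}. A birational sheaf is a homotopy invariant Nisnevich sheaf with no higher Nisnevich cohomology. Kernels, images, cokernels and filtered colimits of birational sheaves, formed in presheaves, are birational. Evaluation on a field is exact.

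\smallskip
(B2) \cite{KL}. If $V\subset X$ has codimension at least $n$, then
\[
 H^{2n}_V(X,\cF(n))=\bigoplus_{v\in V,\ \codim v=n}\cF(\kappa(v)).
\]
This identification is natural in $\cF$, and is compatible with enlarging $V$ and with \'etale pull-back. It follows from the Gysin isomorphism and the cancellation theorem, by stratifying $V$. Strata of codimension greater than $n$ contribute nothing because $\cF$ is birational.

\smallskip
(B3) \cite{KL}, based on~\cite{Lev}. Let $\Delta^m=\spec\Z[y_0,\dots,y_m]/(\sum y_l-1)$. Call a closed subset $V\subset\Delta^m_K$ \emph{admissible} if its intersection with every face, including $\Delta^m_K$ itself, has codimension at least $n$ in that face. Put
\[
 z^n(K,m;\cF)=\varinjlim_{V\text{ admissible}}H^{2n}_V(\Delta^m_K,\cF(n)).
\]
The alternating sum of the restrictions to the faces makes $z^n(K,\bullet;\cF)$ a complex, and naturally in $\cF$
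\[
 H_m\bigl(z^n(K,\bullet;\cF)\bigr)=H^{2n-m}(K,\cF(n)).
\]

\smallskip
(B4) If $K'$ is the function field of a smooth $K$-variety $X$, then $\cF$ restricts to a birational sheaf over $K'$. The group $H^i(K',\cF(n))$ is the colimit of the groups $H^i(U,\cF(n))$ over the dense open subsets $U\subset X$. If $X$ is an affine space, each $U$ has a $K$-point, so $H^i(K,\cF(n))\to H^i(K',\cF(n))$ is injective.

\smallskip
(B5) For $W$ smooth and projective, the zeroth homology sheaf of the motive $M(W)$ is the birational sheaf $h_0(W)$, with values $\CH_0(W_L)$; see~\cite{HK}. The tensor product is right exact for the homotopy $t$-structure, and $\Z(n)[n]$ is connective. Together with duality and~\cite{Akh}, this gives
\[
 H^n(K,h_0(W)(n))=H^n(K,M(W)(n))=\CH^{\dim W+n}(W,n)=A_0(W,K_n^M).
\]
Under this identification, $\deg$ induces the norm map to $K_n^M(K)$.

\smallskip
(B6) \cite{KL}, \cite{Lev}. Let $A$ be a central simple $K$-algebra. The presheaf of spectra $X\mapsto K(X;A)$ on smooth $K$-schemes is the term $f_0$ of a tower $\dots\to f_2\to f_1\to f_0$. The layer $s_q=f_q/f_{q+1}$ is the Eilenberg--MacLane spectrum of $\Z_A(q)[2q]$. For a finite extension $L$ of $K$, the spectrum $f_q(L)$ is $(q-1)$-connected. Indeed, it is the realization of the simplicial spectrum formed by the $K$-theory of $A$ on $\Delta^m_L$ with admissible supports of codimension $\ge q$. These terms are connective, and they are zero for $m<q$.

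\end{document}
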